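\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\hyp}{\mathsf H}
\newcommand{\Orth}{\mathrm O}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}

\title[Borcherds products and hyperlogarithmic identities]{Borcherds products and universal\\ hyperlogarithmic functional identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $k\leq 7$, we construct a functional identity $\sum_i\pm\Phi(U_i)=0$, with pairwise independent algebraic arguments, which is satisfied by \emph{every} hyperlogarithm $\Phi$ of weight at most $k$ on $\PP^1\setminus\{0,1,\infty\}$. This includes the classical and the Nielsen polylogarithms. The arguments are Hecke translates of one Borcherds product in dimension $14$. The proof is uniform in $k$ and uses no computer calculation. At the prime $2$, the construction gives a series of identities with symmetry groups $\Orth^-_{2k}(\F_2)$, whose first member is Abel's five-term relation. We also prove that $14$ is the largest dimension in which $F$ and $1-F$ can both be non-constant Borcherds products, on a lattice containing two hyperbolic planes.
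\end{abstract}

\maketitle

\section{\bf Introduction}

All varieties are complex. We write $P=\PP^1\setminus\{0,1,\infty\}$.

\subsection{Abel's 5-term relation and a quadratic form over $\F_2$}
Let $(V_i)_{i\in\Z/5}$ be elements of $P$ with $1-V_i=V_{i-1}V_{i+1}$. In terms of the Bloch--Wigner dilogarithm $\cL_2$, Abel's relation reads
\[
\cL_2(V_1)+\cdots+\cL_2(V_5)=0 .\tag{$\mathcal Ab$}
\]
The $V_i$ are the five conic fibrations of the quintic del Pezzo surface, and they are permuted, as fibrations, by $\mathfrak S_5$. Pirio \cite{Pi} viewed this group as the Weyl group $W(E_4)$. Passing to $E_5$, $E_6$ and $E_7$, he found identities of weight $3$, $4$ and $5$, and the case of $E_8$, in weight $6$, was settled by Castravet and Pirio \cite{CP}. These identities concern totally antisymmetric hyperlogarithms, which decompose into products beyond weight $2$ (see \cite[\S2.1.4]{Pi}). They do not involve the higher polylogarithms.

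The group $\mathfrak S_5$ is also the orthogonal group $\Orth_4^-(\F_2)$ of the non-split quadratic form on $\F_2^4$. The ten lines of the surface are the ten non-singular vectors, and the five fibrations are the five maximal totally singular subspaces. A line lies in a fibre exactly when the vector is orthogonal to the subspace. We show that this description also extends to higher weight, and that it has a counterpart over every odd prime field.

\subsection{Generalization to higher weights}
Let $H$ be the span of $dz/z$ and $dz/(z-1)$. For $a\in P$ and $\theta\in H^{\otimes w}$, let $L^a_\theta$ be the germ at $a$ of the iterated integral of $\theta$ starting at $a$. It is a \emph{hyperlogarithm of weight $w$} with \emph{symbol} $\theta$. Let $\cA_w$ be the space of \emph{single-valued} hyperlogarithms of weight at most $w$ on $P$ (see \S\ref{SS:hlog}). It contains Zagier's polylogarithms $\cL_n$ for $n\leq w$, and a single-valued version of every hyperlogarithm of weight at most $w$.

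\begin{thm}\label{T:main}
Let $p$ be an odd prime, let $1\leq k\leq 7$, and set $N=2\prod_{i=1}^k(p^i+1)$. There exist a smooth connected quasi-projective variety $Y$ of dimension $14$, morphisms $U_1,\ldots,U_N:Y\to P$ and signs $\epsilon_1,\ldots,\epsilon_N$ with the following properties.
\begin{enumerate}
\item For $i\neq j$, the form $dU_i\wedge dU_j$ is not identically zero.
\item For every $\Phi\in\cA_k$, one has on the whole of $Y$
\[
\sum_{i=1}^N\epsilon_i\,\Phi(U_i)=0 .
\]
\item For every $y\in Y$, every $w\leq k$ and every $\theta\in H^{\otimes w}$, one has near $y$
\[
\sum_{i=1}^N\epsilon_i\,L_\theta^{U_i(y)}(U_i)=0 .
\]
\item Conversely, suppose that $\sum_iG_i(U_i)=0$ for germs $G_i$ of hyperlogarithms on $P$. Then all the $G_i$ have weight at most $k$, and the weight $k$ part of $G_i$ has symbol $\epsilon_i\theta$ for some $\theta$ independent of $i$.
\end{enumerate}
\end{thm}

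Call $\Phi$ \emph{alternating} if $\Phi(1-z)=\Phi(1/z)=-\Phi(z)$.

\begin{thm}\label{T:two}
Let $2\leq k\leq7$ and $N_k=\prod_{i=2}^k(2^i+1)$. There exist a smooth connected quasi-projective variety $Y$ of dimension $14$ and morphisms $V_1,\ldots,V_{N_k}:Y\to P$, with $dV_i\wedge dV_j\not\equiv0$ for $i\neq j$, such that
\[
\sum_{i=1}^{N_k}\Phi(V_i)=0\qquad\text{for every alternating }\Phi\in\cA_k .\tag{$\mathcal Ab_k$}
\]
A group of automorphisms of $Y$ permutes the $N_k$ foliations transitively, through the action of $\Orth^-_{2k}(\F_2)$ on maximal totally singular subspaces. For $k=2$ and $\Phi=\cL_2$, the identity is $(\mathcal Ab)$.
\end{thm}
\[
\begin{array}{|c||c|c|c|c|c|c|}\hline
k&2&3&4&5&6&7\\ \hline
N_k&5&45&765&25\,245&1\,640\,925&211\,679\,325\\ \hline
\end{array}
\]

Both theorems come from one modular function $\lambda$ for a lattice of signature $(2,14)$, such that $\lambda$ and $1-\lambda$ are Borcherds products. The weight reached is $\frac12(2+14)-1=7$. Our last result shows that this signature is extremal.

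\begin{thm}\label{T:bound}
Let $M$ be an even lattice of signature $(2,n)$, $n\geq 3$, containing two orthogonal hyperbolic planes. Suppose that $F$ is non-constant and that $F$ and $1-F$ are both Borcherds products of weight $0$ for $M$. Then $n\leq14$. The value $n=14$ occurs.
\end{thm}

Let us comment on these statements.
\begin{itemize}
\item Restricting to a general surface in $Y$, Theorem \ref{T:main} gives planar webs on which each of the $2^7$ words of weight $7$, and each shorter word, defines an abelian relation.
\item By (1), no two arguments are functions of one another. So nothing cancels through inversion, distribution or any other one-variable relation.
\item Taking $\Phi=\cL_n$ gives one equation, with coefficients $\pm1$, satisfied by all the classical polylogarithms of weight $n\leq7$.
\item We do \emph{not} settle whether non-trivial identities exist in every weight. For the classical polylogarithm alone, weight $7$ was already reached by Gangl \cite{Ga}, with far fewer terms and with rational arguments. Our arguments are algebraic functions.
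\end{itemize}

\subsection{Context and motivations}

\subsubsection{Functional identities of polylogarithms and hyperlogarithms}
Kummer found identities for the classical polylogarithms up to weight $5$. Goncharov's trilogarithm identity \cite{Go} comes from projective geometry and underlies his proof of Zagier's conjecture in weight $3$. Weights $6$ and $7$ are due to Gangl \cite{Ga}, whose weight $7$ equation was found and checked by computer. The search for a series of webs continuing the 3-term and 5-term relations was proposed by Griffiths \cite{Gr}, and it motivates \cite{Pi,CP}.

Much less is known for the other iterated integrals on $P$. Wojtkowiak \cite{Wo} developed general criteria for their functional equations. Charlton, Gangl and Radchenko \cite{CGR} proved that the Nielsen polylogarithm $S_{3,2}$ satisfies the five-term relation modulo $\mathrm{Li}_5$ and products, and gave further Nielsen identities up to weight $8$, as well as some general families. Identities in all weights are known for polylogarithms of several variables \cite{MR}. We know of no earlier identity with pairwise independent arguments which holds for all hyperlogarithms of weight $k$ on $P$, even for $k=4$.

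We borrow two ideas from this literature. The first is to test an identity on the divisors of its arguments \cite{Za,Wo,Pi}. The second is to obtain the cancellation from the sign character of a reflection group \cite{Pi,CP}.

\subsubsection{Borcherds products}
Linear relations among Borcherds products \cite{Bo} appear in the study of the moduli of cubic surfaces \cite{AF} and of Enriques surfaces \cite{Ko,FS}. The lattice used below belongs to a series for which Laza and O'Grady \cite{LO} studied relations between Heegner divisors, and we claim no novelty for the Borcherds product itself. Multiplicative Hecke operators were applied to such products by Gritsenko and Nikulin \cite{GN}. The case $k=1$ of Theorem \ref{T:main} is a multiplicative symmetry of the kind studied by Heim and Murase \cite{HM}. The new point is that, when $\lambda$ and $1-\lambda$ are both products, symmetries of this kind persist for iterated integrals.

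\subsection{Structure of the paper}
Section \ref{S:prel} gives a criterion for hyperlogarithmic identities and states the results that we quote. Section \ref{S:main} constructs $\lambda$ and its translates and proves the identities. Section \ref{S:misc} treats the link with Abel's relation and proves Theorem \ref{T:bound}. Section \ref{S:questions} lists some open problems.

\section{\bf Preliminary material: hyperlogarithms and Borcherds products}\label{S:prel}

\subsection{Hyperlogarithms and their identities}\label{SS:hlog}

\subsubsection{}
The germs $L^a_\theta$ depend linearly on $\theta$. They are defined by $L^a_1=1$ and
\[
dL^a_{\omega\otimes\theta}=L^a_\theta\,\omega,\qquad L^a_{\omega\otimes\theta}(a)=0\qquad(\omega\in H).
\]
A germ of hyperlogarithm at $a$ is a finite sum of such germs. Let $\gamma_1,\ldots,\gamma_w$ be loops at $a$, acting by analytic continuation. By Chen's formula \cite{Ch}, the product of the operators $\gamma_j-1$, in the appropriate order, kills all hyperlogarithms of weight less than $w$ and acts in weight $w$ by
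\begin{equation}\label{E:chen}
L^a_{\omega_1\otimes\cdots\otimes\omega_w}\longmapsto\prod_{j=1}^w\int_{\gamma_j}\omega_j .
\end{equation}

Set $\cA_0=\C$. For $w\geq1$, let $\cA_w$ be the space of smooth functions $\Phi:P\to\C$ such that
\[
d\Phi\in\cA_{w-1}\cdot(H\oplus\overline H).
\]
These spaces increase with $w$, and $\cA_v\cA_w\subset\cA_{v+w}$. Brown's single-valued multiple polylogarithms of weight $w$ belong to $\cA_w$, by their differential equations \cite{Br}. The same holds \cite[\S7]{Za} for Zagier's function
\[
\cL_w(z)=\Re_w\sum_{j=0}^{w-1}\frac{2^jB_j}{j!}\,\log^j|z|\ \mathrm{Li}_{w-j}(z),
\]
where $\Re_w$ is the real part for $w$ odd and the imaginary part for $w$ even.

\subsubsection{}
Let $\Omega$ be a connected complex manifold and $(U_x)_{x\in\cX}$ a finite family of holomorphic maps $\Omega\to P$. Let $\cF_1\subset\C^\cX$ be a subspace which contains the constants and is stable under complex conjugation. Assume that
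\begin{equation}\label{E:hyp}
\text{for each }\omega\in H,\text{ the vector-valued form }(U_x^*\omega)_{x\in\cX}\text{ takes its values in }\cF_1 .
\end{equation}
Let $\cF_w$ be the span of the pointwise products of $w$ elements of $\cF_1$, with $\cF_0$ the constants.

\begin{prop}\label{P:crit}
\begin{enumerate}
\item For $y\in\Omega$ and $\theta\in H^{\otimes w}$, the germ $\big(L_\theta^{U_x(y)}(U_x)\big)_x$ takes its values in $\cF_w$.
\item Suppose that a group $G$ acts on $\Omega$ and acts transitively on $\cX$. Suppose also that $\cF_1$ is $G$-stable and that $U_{gx}(gy)=U_x(y)$ for all $g,x,y$. Then for $\Phi\in\cA_w$, the function $\big(\Phi(U_x)\big)_x$ takes its values in $\cF_w$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $w$, the case $w=0$ being clear. In both cases, \eqref{E:hyp} and the induction hypothesis show that the differential of the vector takes its values in $\cF_{w-1}\cF_1\subset\cF_w$. So the vector has a constant class $\kappa\in\C^\cX/\cF_w$. In (1) the vector vanishes at $y$, hence $\kappa=0$.

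In (2) the vector is a $G$-equivariant map $\Omega\to\C^\cX$, so $\kappa$ is $G$-invariant. Averaging over the finite image of $G$ in the permutations of $\cX$ gives a $G$-invariant representative of $\kappa$. By transitivity this representative is a constant function, hence $\kappa=0$.
\end{proof}

\subsection{Lattices and Borcherds products}\label{SS:lattices}
Let $M$ be an even lattice of signature $(2,n)$ with $n\geq3$, and let $M^\vee$ be its dual. Let $\cD$ be one of the two components of
\[
\{[z]\in\PP(M\otimes\C)\ :\ (z,z)=0,\ (z,\bar z)>0\}.
\]
A vector $u$ of negative norm $(u,u)$ defines a smooth connected hypersurface $\cD_u=u^\perp\cap\cD$. The $\cD_u$ with $u\in M^\vee$ of bounded norm form a locally finite family. Let $\Orth^+(M)$ be the group of isometries of $M$ preserving $\cD$. Let $\Gamma_M$ be the normal subgroup of those which have determinant $1$ and act trivially on $M^\vee/M$.

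We write $\hyp=\Z e+\Z f$ for the hyperbolic plane, with $(e,e)=(f,f)=0$ and $(e,f)=1$. The root lattices $E_8$ and $D_4$ are taken negative definite. We use the following results.

\begin{enumerate}
\item[\bf (a)] If $\Gamma\subset\Orth^+(M)$ has finite index, then $\Gamma\backslash\cD$ has a normal projective compactification with boundary of dimension at most $1$ \cite{BB}. Hence $\Gamma$-invariant meromorphic functions on $\cD$ are rational, and $\Gamma$-invariant holomorphic functions are constant.

\item[\bf (b)] If $M^\vee/M$ can be generated by $\operatorname{rank}M-2$ elements, then $M$ is determined by its signature and its discriminant form \cite[Cor.~1.13.3]{Ni}.

\item[\bf (c)] Suppose that $M$ contains $\hyp\oplus\hyp\oplus E_8$. Then $\Gamma_M$ has no non-trivial character \cite[Thm.~1.7]{GHS}. Moreover $\Gamma_M$ is transitive on the primitive vectors of $M^\vee$ with given norm and given class in $M^\vee/M$ (Eichler's criterion, \cite[Prop.~3.3]{GHS}).

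\item[\bf (d)] The Weil representation on $\C[M^\vee/M]$ is given by
\[
\rho(T)\mathfrak e_\gamma=e^{\pi i(\gamma,\gamma)}\mathfrak e_\gamma,\qquad
\rho(S)\mathfrak e_\gamma=\frac{e^{\pi i(n-2)/4}}{\sqrt{|M^\vee/M|}}\sum_\delta e^{-2\pi i(\gamma,\delta)}\mathfrak e_\delta .
\]
Let $\varphi=\sum c(\gamma,m)q^m\mathfrak e_\gamma$ be a weakly holomorphic modular form of weight $1-n/2$ for $\rho$, with $c(\gamma,m)\in\Z$ for $m\leq0$. By \cite[Thm.~13.3]{Bo}, there is a meromorphic modular form $\Psi_\varphi$ of weight $c(0,0)/2$ for $\Gamma_M$, with a character, whose zeros and poles lie on the $\cD_u$, $u\in M^\vee$. For $u$ primitive in $M^\vee$, its order along $\cD_u$ is
\begin{equation}\label{E:order}
\sum_{j\geq1}c\big(ju,\ j^2(u,u)/2\big).
\end{equation}
A \emph{Borcherds product} is a non-zero constant multiple of some $\Psi_\varphi$.
\end{enumerate}

\subsection{Finite quadratic spaces}\label{SS:finite}
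For the following facts see \cite[Chaps.~7 and 11]{Ta}. Let $(E,Q)$ be a quadratic space of dimension $2m$ over a finite field $\F_\ell$, with non-degenerate polar form $b$. A non-singular vector $r$, meaning $Q(r)\neq0$, defines the reflection $\tau_r(x)=x-b(x,r)\,r/Q(r)$.

\begin{enumerate}
\item[\bf (e)] Suppose that $E$ is split. It has $2\prod_{i=1}^{m-1}(\ell^i+1)$ totally singular subspaces of dimension $m$, called \emph{Lagrangians}. A totally singular subspace of dimension $m-1$ lies in exactly two of them, which are then called \emph{adjacent}. The Lagrangians containing a given subspace are connected under adjacency. There is a sign function $\epsilon$ on Lagrangians which takes opposite values on adjacent ones. Since $\tau_r\Lambda$ is adjacent to $\Lambda$, one has $\epsilon(\tau_r\Lambda)=-\epsilon(\Lambda)$.

\item[\bf (f)] Suppose that $E$ is not split. Its maximal totally singular subspaces $W$ have dimension $m-1$, and there are $\prod_{i=2}^m(\ell^i+1)$ of them. Each $W^\perp/W$ is an anisotropic plane. The group $\Orth(E)$ is generated by reflections. By Witt's theorem, every isometry $W^\perp/W\to W'^\perp/W'$ is induced by an element of $\Orth(E)$.
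\end{enumerate}

\section{\bf Main section: proofs}\label{S:main}

\subsection{A modular function with three special fibres}\label{SS:lambda}
Call an even lattice $M$ of signature $(2,14)$ \emph{admissible} if $M^\vee/M\simeq(\Z/2)^2$ and every vector of $M^\vee\setminus M$ has odd integral norm. By {\bf (b)}, every admissible lattice is isometric to
\[
L=\hyp\oplus\hyp\oplus E_8\oplus D_4 .
\]
A \emph{marking} of $M$ is a labelling $\delta_0,\delta_1,\delta_\infty$ of the three non-zero classes of $M^\vee/M$. Vectors in $\delta_s$ are said to have \emph{colour} $s$. Two vectors of the same colour have integral scalar product. Two vectors of different colours have scalar product in $\frac12+\Z$, because their sum has odd norm. Set
\[
\Delta(M)=\{u\in M^\vee:(u,u)=-1\},\qquad Z_s=\sum_{\pm u\,\in\,\Delta(M)\cap\delta_s}\cD_u .
\]
The divisors $Z_0,Z_1,Z_\infty$ are reduced and non-zero, and no two have a common component. For $u\in\Delta(M)$, the reflection $\sigma_u(x)=x+2(x,u)u$ belongs to $\Orth^+(M)$. It fixes the colour of $u$ and exchanges the other two.

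\begin{prop}\label{P:lambda}
For a marked admissible lattice $M$, there is a unique meromorphic function $\lambda_M$ on $\cD$ which is invariant under a finite index subgroup of $\Orth^+(M)$ and satisfies
\[
\dv(\lambda_M)=Z_0-Z_\infty,\qquad \dv(1-\lambda_M)=Z_1-Z_\infty .
\]
Both $\lambda_M$ and $1-\lambda_M$ are Borcherds products of weight $0$.
\end{prop}

\begin{proof}
For $s\in\{0,1\}$, put $v_s=\mathfrak e_{\delta_s}-\mathfrak e_{\delta_\infty}$. The formulas in {\bf (d)}, with $n=14$, give $\rho(T)v_s=\rho(S)v_s=-v_s$. Dedekind's function satisfies
\[
\eta^{-12}(\tau+1)=-\eta^{-12}(\tau),\qquad \eta^{-12}(-1/\tau)=-\tau^{-6}\eta^{-12}(\tau).
\]
Hence
\[
\eta^{-12}v_s=(q^{-1/2}+12q^{1/2}+\cdots)\,v_s
\]
is a weakly holomorphic form for $\rho$ of weight $-6=1-14/2$. Its Borcherds product $\Psi_s$ has weight $0$, and has divisor $Z_s-Z_\infty$ by \eqref{E:order}. It is $\Gamma_M$-invariant by {\bf (c)}.

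Let $u\in\Delta(M)$ have colour $1$. The reflection $\sigma_u$ exchanges $Z_0$ and $Z_\infty$. So the $\Gamma_M$-invariant function $\Psi_0\cdot(\Psi_0\circ\sigma_u)$ has no zero or pole, and it is a non-zero constant by {\bf (a)}. Since $\sigma_u$ fixes $\cD_u$ pointwise, $\Psi_0^2$ equals this constant on $\cD_u$. Therefore $\Psi_0$ restricts to a non-zero constant on $\cD_u$.

By {\bf (c)}, the group $\Gamma_M$ permutes the components of $Z_1$ transitively. So we may rescale $\Psi_0$ to be equal to $1$ on all of them. Then $(1-\Psi_0)/\Psi_1$ is holomorphic and $\Gamma_M$-invariant, hence a non-zero constant. We take $\lambda_M=\Psi_0$.

By {\bf (a)}, two solutions have constant quotient. Evaluating on $Z_1$ shows that this quotient is $1$.
\end{proof}

By uniqueness, $\lambda_M$ is compatible with isometries of marked lattices. Also, changing the marking by a permutation of $\{0,1,\infty\}$ composes $\lambda_M$ with the corresponding automorphism of $P$.

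\subsection{The Hecke translates}\label{SS:hecke}
Fix a marking of $L$, a prime $p$ and an integer $k$ with $1\leq k\leq7$. Put
\[
E=L/(L\cap pL^\vee),\qquad Q(\bar x)=\tfrac12(x,x)\bmod p,\qquad \cR=\{u\in L^\vee:(u,u)=-p\}.
\]
\begin{itemize}
\item If $p$ is odd, then $E=L/pL=L^\vee/pL^\vee$ is non-degenerate of dimension $16$. It is split because $\det L=4$ is a square.
\item If $p=2$, then $E=L/2L^\vee$. It is the sum of a split space of dimension $12$, coming from $\hyp\oplus\hyp\oplus E_8$, and of the anisotropic plane $D_4/2D_4^\vee$. So it is non-split of dimension $14$. In this case $\cR\subset L$.
\end{itemize}
In both cases every $u\in\cR$ has a reduction $\bar u\in E$.

For a maximal totally singular subspace $W\subset E$, let $M_W$ be its preimage in $L$, \emph{equipped with the form $\frac1p(\cdot,\cdot)$}. All these lattices have the same domain $\cD$.

\begin{lem}\label{L:MW}
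The lattice $M_W$ is admissible, and $\Delta(M_W)=\{u\in\cR:\bar u\in W^\perp\}$. Its discriminant group is canonically $L^\vee/L$ if $p$ is odd, and $W^\perp/W$ if $p=2$.
\end{lem}

\begin{proof}
The lattice $M_W$ is even because $Q$ vanishes on $W$. Its dual consists of the $y$ with $(y,M_W)\subset p\Z$.

Let $p$ be odd. Since $pL\subset M_W$ and $W^\perp=W$, the dual is $\{y\in L^\vee:\bar y\in W\}$. It contains $pL^\vee$, so $M_W^\vee/M_W\to L^\vee/L$ is bijective. For $y$ in a non-zero class, $(y,y)$ is an odd multiple of $p$.

Let $p=2$. Since $2L^\vee\subset M_W$, the dual is $\{y\in L:\bar y\in W^\perp\}$. So $M_W^\vee/M_W=W^\perp/W$. This plane is anisotropic, so $(y,y)/2$ is odd for $y$ in a non-zero class.

The description of $\Delta(M_W)$ follows in both cases.
\end{proof}

Fix a totally singular subspace $W_0\subset E$ of dimension $7-k$. A \emph{frame} is a maximal totally singular subspace $W\supset W_0$ together with a marking of $M_W$. For $p$ odd we allow only the marking inherited from $L$. For $p=2$ we allow all six markings. Let $\cX$ be the set of frames.

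The space $W_0^\perp/W_0$ is split of dimension $2k+2$ for $p$ odd, and non-split of dimension $2k$ for $p=2$. By \S\ref{SS:finite}, $|\cX|=N$ in the first case and $|\cX|=6N_k$ in the second.

For a frame $x$ with subspace $W$, set
\[
U_x=\lambda_{M_W}.
\]
Let $\Omega\subset\cD$ be the connected open set where all the $U_x$ take values in $P$.

Let $\Gamma$ be the group of elements of $\Orth^+(L)$ congruent to the identity modulo $2p$. It is torsion-free by Minkowski's lemma. It fixes every frame, so it fixes every $U_x$. By {\bf (a)}, the quotient $Y=\Gamma\backslash\Omega$ is a smooth connected quasi-projective variety of dimension $14$, and the $U_x$ are morphisms $Y\to P$. We work on $\Omega$ from now on.

\begin{lem}\label{L:lift}
\begin{enumerate}
\item Let $p$ be odd. Let $\xi\in E\setminus\{0\}$, $\delta\in L^\vee/L$ and $\nu\in\Z$. Assume that $\nu\equiv(\xi,\xi)\bmod p$, and that $\nu$ is even exactly when $\delta=0$. Then $\xi=\bar u$ for some $u\in\delta$ of norm $\nu$.
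\item Let $p=2$. Every non-singular $\xi\in E$ is the reduction of an element of $\cR$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $L=(\Z e+\Z f)\oplus K$ with $K=\hyp\oplus E_8\oplus D_4$. The $\Orth(L)$-orbit of $f$ contains $e$. For $v\in K$, it also contains $e+v-\frac12(v,v)f$, which is the image of $e$ under an Eichler transvection. So this orbit spans $L$. After changing the decomposition, we may therefore assume that $\xi$ is the reduction of $ae+b_0f+y_1$, with $y_1\in K$ and $a$ prime to $p$.

(1) Since $K$ contains $\hyp$, there is $y_0\in K^\vee$ of class $\delta$ and norm $\nu$. Choose $y\in y_0+aK$ with $\bar y=\bar y_1$. Then $(y,y)\equiv\nu\bmod 2a$, so $b_1=(\nu-(y,y))/2a$ is an integer. The vector $u=ae+b_1f+y$ has class $\delta$ and norm $\nu$. Comparing norms modulo $p$ gives $b_1\equiv b_0$, so $\bar u=\xi$.

(2) We may take $a=1$. The vector $u=e-\big(1+\frac12(y_1,y_1)\big)f+y_1$ has norm $-2$, and $Q(\xi)=1$ gives $\bar u=\xi$.
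\end{proof}

For $p$ odd, it follows that every non-zero vector of $W$ is the reduction of elements of $\Delta(M_W)$ of all three colours. For every $p$, it follows that
\begin{equation}\label{E:span}
\text{the reductions of the elements of }\Delta(M_W)\text{ span }W^\perp .
\end{equation}

Let $G\subset\Orth^+(L)$ be generated by the reflections in the vectors $r\in L$ with $(r,r)=-2$ and $\bar r\in W_0^\perp$. Such a reflection acts trivially on $L^\vee/L$, and acts on $E$ as $\tau_{\bar r}$. So $G$ acts on $\cX$, on $\Omega$ and on $Y$, and one has $U_{gx}(gy)=U_x(y)$.

\begin{lem}\label{L:trans}
The group $G$ is transitive on $\cX$. For $p=2$, it maps onto $\Orth(W_0^\perp/W_0)$.
\end{lem}

\begin{proof}
For $p=2$, this follows from Lemma \ref{L:lift}(2) and {\bf (f)}.

Let $p$ be odd. By {\bf (e)}, it suffices to exchange two adjacent Lagrangians $W,W'\supset W_0$. Put $I=W\cap W'$. The plane $I^\perp/I$ is hyperbolic, so $I^\perp$ contains a vector of norm $-2$. By Lemma \ref{L:lift}(1), this vector lifts to some $r\in L$ of norm $-2$. The reflection in $r$ belongs to $G$. It fixes $I$ and does not preserve $W$, so it maps $W$ to $W'$.
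\end{proof}

\subsection{Independence of the arguments}

\begin{prop}\label{P:indep}
If the frames $x,x'$ have distinct subspaces $W,W'$, then $dU_x\wedge dU_{x'}\not\equiv0$.
\end{prop}

\begin{proof}
Suppose that $dU_x\wedge dU_{x'}\equiv0$. By {\bf (a)}, the pair $(U_x,U_{x'})$ maps into an irreducible curve in $\PP^1\times\PP^1$ which is finite over both factors. If one of the two functions is a holomorphic map to $\PP^1$ near a point of $\cD$, the other one omits an open set of values near that point. It is then a holomorphic map there as well. So $U_x$ and $U_{x'}$ have the same indeterminacy locus. For each of them, this locus is the intersection of its divisors $Z_0$ and $Z_\infty$.

Let $M$ be admissible. The elements of $\Delta(M)$ lying in a negative definite subspace form a simply laced root system: they have norm $-1$, their scalar products lie in $\frac12\Z$, and they are stable under their own reflections. A subsystem of type $A_2$ contains all three colours. Conversely, two roots of different colours generate a subsystem of type $A_2$.

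Let $u\in\Delta(M_W)$. The $24$ vectors of norm $-1$ of $D_4^\vee$ form a root system of type $D_4$ which contains all three colours. So by {\bf (c)}, $u$ lies in a subsystem of type $D_4$ of $\Delta(M_W)$. In it, choose two distinct subsystems of type $A_2$ containing $u$. They span planes $\Pi_1,\Pi_2$ with $\Pi_1\cap\Pi_2=\Q u$, and $\Pi_1+\Pi_2$ is negative definite.

Each $\cD\cap\Pi_i^\perp$ lies in the indeterminacy locus of $U_x$, hence in that of $U_{x'}$. By local finiteness, $\Pi_i$ contains elements of $\Delta(M_{W'})$ of colours $0$ and $\infty$. So the roots of $\Delta(M_{W'})$ in $\Pi_1+\Pi_2$ form a system of rank $3$ with two distinct subsystems of type $A_2$. This system must be $A_3$, in which two such subsystems share a root. That root lies in $\cR\cap\Q u=\{\pm u\}$.

We have shown that $\Delta(M_W)\subset\Delta(M_{W'})$. By \eqref{E:span}, this forces $W=W'$.
\end{proof}

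\subsection{Residues and signs}
For $u\in\cR$, $\omega\in H$ and a frame $x$ with subspace $W$, let $R_u^\omega(x)$ be the residue of $U_x^*\omega$ along $\cD_u$. By Proposition \ref{P:lambda} and Lemma \ref{L:MW},
\begin{equation}\label{E:res}
R_u^\omega(x)=
\begin{cases}
\Res_s(\omega)&\text{if }\bar u\in W^\perp\text{ and }u\text{ has colour }s\text{ in }x,\\
0&\text{if }\bar u\notin W^\perp .
\end{cases}
\end{equation}
Let $\cF_1\subset\C^\cX$ be spanned by the constants and the functions $R_u^\omega$. It is $G$-stable and defined over $\Q$.

\begin{lem}\label{L:F1}
Condition \eqref{E:hyp} holds for $\cF_1$.
\end{lem}

\begin{proof}
The annihilator of $\cF_1$ is spanned by integral vectors $(n_x)$. For such a vector, the $\Gamma$-invariant functions $\prod_xU_x^{n_x}$ and $\prod_x(1-U_x)^{n_x}$ have no zero or pole on $\cD$. They are constant by {\bf (a)}. Taking logarithmic derivatives gives $\sum_xn_xU_x^*\omega=0$ for all $\omega\in H$.
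\end{proof}

We now attach a sign to each frame $x$, with subspace $W$.

For $p$ odd, $W$ is a Lagrangian, and we set $\epsilon(x)=\epsilon(W)$ as in {\bf (e)}.

For $p=2$, let $\alpha,\beta\in W^\perp$ represent the classes of colours $0$ and $1$. Fix $\zeta\in\F_4\setminus\F_2$. Since $Q(\alpha+\zeta\beta)=1+\zeta+\zeta^2=0$, the space
\[
\Lambda_x=(W\otimes\F_4)\oplus\F_4(\alpha+\zeta\beta)
\]
is a Lagrangian of $E\otimes\F_4$. It depends only on $x$, and we set $\epsilon(x)=\epsilon(\Lambda_x)$.

Let $r\in W_0^\perp$ be non-singular. The reflection $\tau_r$ acts on $\cX$: it moves $W$, and for $p=2$ it also transports the marking of $W^\perp/W$. By {\bf (e)},
\begin{equation}\label{E:sign}
\epsilon(\tau_rx)=-\epsilon(x).
\end{equation}

\begin{prop}\label{P:cancel}
For every $h\in\cF_k$, one has $\sum_{x\in\cX}\epsilon(x)\,h(x)=0$.
\end{prop}

\begin{proof}
We may assume that $h=R_{u_1}^{\omega_1}\cdots R_{u_w}^{\omega_w}$ with $0\leq w\leq k$. Let $S\subset E$ be spanned by $W_0$ and the $\bar u_j$. Then $\dim S\leq7$.

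For $p$ odd, this gives $\dim S^\perp\geq9$, while totally singular subspaces have dimension at most $8$. For $p=2$, it gives $\dim S^\perp\geq7$, while totally singular subspaces have dimension at most $6$. In both cases $S^\perp$ contains a non-singular vector $r$.

The reflection $\tau_r$ fixes each $\bar u_j$, so $h(\tau_rx)=h(x)$ by \eqref{E:res}. By \eqref{E:sign}, the sum equals its own negative.
\end{proof}

\subsection{The identities}\label{SS:end}
By Lemmas \ref{L:trans} and \ref{L:F1}, Proposition \ref{P:crit} applies. Together with Proposition \ref{P:cancel}, it gives for every prime $p$
\begin{equation}\label{E:ident}
\sum_{x\in\cX}\epsilon(x)\,\Phi(U_x)=0,\qquad \sum_{x\in\cX}\epsilon(x)\,L_\theta^{U_x(y)}(U_x)=0,
\end{equation}
for all $\Phi\in\cA_k$, all $y\in\Omega$ and all $\theta\in H^{\otimes w}$ with $w\leq k$.

\begin{proof}[Proof of Theorem \ref{T:main}]
Part (1) is Proposition \ref{P:indep}, and parts (2) and (3) are \eqref{E:ident}.

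For (4), identify frames with their subspaces and suppose that $\sum_WG_W(U_W)=0$ near a point of $\Omega$. Let $w\geq k$ be an upper bound for the weights of the $G_W$. Let $\theta_W\in H^{\otimes w}$ be the symbol of the weight $w$ part of $G_W$. Take $u_1,\ldots,u_w\in\cR$, with colours $s_1,\ldots,s_w$. Continue the relation along meridians of the $\cD_{u_j}$. By \eqref{E:chen} and \eqref{E:res},
\[
\sum_{W\,\ni\,\bar u_1,\ldots,\bar u_w}(\Res_{s_1}\otimes\cdots\otimes\Res_{s_w})(\theta_W)=0 .
\]
By Lemma \ref{L:lift}, the non-zero singular vectors $\bar u_j$ and the colours $s_j$ can be prescribed independently. The functionals $\Res_s$ span the dual of $H$. Hence
\[
\sum_{W\supset I}\theta_W=0
\]
for every totally singular $I\supset W_0$ with $1\leq\dim I/W_0\leq w$.

If $w>k$, we may take $I=W$ and obtain $\theta_W=0$. So all the weights are at most $k$. For $w=k$, we take $\dim I=7$ and obtain $\theta_W=-\theta_{W'}$ for adjacent $W,W'$. By {\bf (e)}, $\epsilon(W)\theta_W$ is independent of $W$.
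\end{proof}

\begin{proof}[Proof of Theorem \ref{T:two}]
Let $p=2$ and fix $W$. The reflection in a non-singular vector of $W^\perp$ fixes $W$ and exchanges two colours. So by \eqref{E:sign}, a transposition of the marking reverses $\epsilon(x)$. It also reverses $\Phi(U_x)$ when $\Phi$ is alternating. Thus the six frames with subspace $W$ contribute equally to the first sum in \eqref{E:ident}.

Let the $V_i$ be the functions $U_x$, for one frame of sign $+1$ above each $W$. Then $(\mathcal Ab_k)$ follows. Independence is Proposition \ref{P:indep}, and the symmetry is Lemma \ref{L:trans}. The case $k=2$ is identified in \S\ref{SS:abel}.
\end{proof}

\section{\bf Miscellaneous}\label{S:misc}

\subsection{Explicit version of $(\mathcal Ab_2)$}\label{SS:abel}
Let $p=k=2$. Identify $W_0^\perp/W_0$ with the space of even subsets $A$ of $\Z/5$, with $Q(A)=|A|/2\bmod2$. The non-singular vectors are the pairs, and the non-zero singular vectors are the $4$-subsets. The three colours attached to a $4$-subset are its three partitions into two pairs.

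Let $Z_{ij}$ be the sum of the $\cD_u$, for the $\pm u\in\cR$ such that $\bar u$ lies in $W_0^\perp$ and maps to $\{i,j\}$. Choose the markings so that
\begin{align*}
\dv(V_i)&=Z_{i,i+3}+Z_{i+1,i+2}-Z_{i,i+2}-Z_{i+1,i+3},\\
\dv(1-V_i)&=Z_{i,i+1}+Z_{i+2,i+3}-Z_{i,i+2}-Z_{i+1,i+3}.
\end{align*}
These five frames have the same sign, since a $5$-cycle is a product of four reflections. Comparing divisors and using {\bf (a)}, we get $1-V_i=c_iV_{i-1}V_{i+1}$ with constants $c_i\neq0$. This gives two expressions for $V_4$:
\[
V_4=\frac{c_2V_1+V_2-1}{c_2c_3V_1V_2}=\frac{V_1+c_1V_2-1}{c_1c_5V_1V_2}.
\]
Since $V_1$ and $V_2$ are independent, $c_1=c_2=1$. By cyclic symmetry all the $c_i$ equal $1$. So $(\mathcal Ab_2)$ for $\Phi=\cL_2$ is exactly $(\mathcal Ab)$. This completes the proof of Theorem \ref{T:two}.

\subsection{Classical polylogarithms in the series $(\mathcal Ab_k)$}
For $n$ even, $\cL_n(1/z)=-\cL_n(z)$. Hence
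\[
\Phi_n(z)=\cL_n(z)+\cL_n\Big(1-\frac1z\Big)+\cL_n\Big(\frac1{1-z}\Big)
\]
is alternating. It is not zero, since $\Phi_n(e^{i\pi/3})=3\sum_{j\geq1}\sin(j\pi/3)/j^n>0$. So $(\mathcal Ab_4)$ and $(\mathcal Ab_6)$ contain non-trivial equations for $\cL_4$ and $\cL_6$ in which every coefficient is $1$.

\subsection{The bound on the dimension}

\begin{proof}[Proof of Theorem \ref{T:bound}]
The value $n=14$ occurs by Proposition \ref{P:lambda}. Suppose that $n\geq15$, and write
\[
M=(\Z e_1+\Z f_1)\oplus(\Z e_2+\Z f_2)\oplus M_0 .
\]
For $s\in\{0,1,\infty\}$, let $\Sigma_s$ be the set of primitive $u\in M^\vee$ such that $\cD_u$ is a component of the fibre $F=s$. By hypothesis, these three fibres have no other components. By \eqref{E:order}, the norms occurring in $\Sigma_s$ are bounded. Also, whether a primitive $u$ lies in $\Sigma_s$ depends only on its norm and its class in $M^\vee/M$. Write $\|u\|^2=-(u,u)$, and call $u$ \emph{long} if $\|u\|^2>1$.

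\smallskip
\emph{Step 1: at least two of the sets $\Sigma_s$ contain long vectors.}
Let $\varphi\neq0$ be a form as in {\bf (d)}. The form $\eta^{12}\varphi$ has negative weight $7-n/2$ for a unitary representation, so it is not holomorphic at the cusp. Hence the lowest exponent $-m$ of $\varphi$ satisfies $m>1/2$.

Choose $\gamma$ with $c(\gamma,-m)\neq0$. There is a primitive vector $u=e_1+af_1+x$, with $a\in\Z$ and $x\in M_0^\vee$, of class $\gamma$ and norm $-2m$. It is long, and \eqref{E:order} equals $c(\gamma,-m)\neq0$ for it.

Apply this to the forms giving $F$ and $1-F$, and to their difference. All three are non-zero because $F$ is not constant. We find that the union of any two of the $\Sigma_s$ contains a long vector, which proves the claim.

\smallskip
\emph{Step 2: two of the fibres meet away from the third.}
Choose $u$ in $\Sigma_0\cup\Sigma_1\cup\Sigma_\infty$ with $\|u\|^2$ maximal. Choose a long $v$ in another of the three sets. Without changing their norms or classes, we may replace them by
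\[
u=e_1+af_1+x,\qquad v=e_2+a'f_2+tf_1+x'\qquad(x,x'\in M_0^\vee).
\]
The integer $t$ is arbitrary, and we choose it so that $|(u,v)|\leq1/2$. Then $\Z u+\Z v$ is negative definite and primitive in $M^\vee$. For non-zero integers $i,j$,
\[
\|iu+jv\|^2\ \geq\ i^2\|u\|^2+j^2\|v\|^2-|ij|\ >\ \|u\|^2+(i^2+j^2-|ij|-1)\ \geq\ \|u\|^2 .
\]
So $\cD_u$ and $\cD_v$ are the only components of the three fibres which contain the non-empty set $\cD_u\cap\cD_v$. A general point $z$ of this set therefore has a neighbourhood disjoint from the third fibre.

After composing $F$ with an automorphism of $P$, we may assume that $u\in\Sigma_0$ and $v\in\Sigma_\infty$. In suitable local coordinates at $z$, we then have $F=z_1^{\mu}/z_2^{\nu}$ with $\mu,\nu>0$. This function takes the value $1$ in every neighbourhood of $z$, a contradiction.
\end{proof}

\section{\bf Questions and perspectives}\label{S:questions}

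\subsection{Weight eight}
Is there an identity with pairwise independent algebraic arguments which holds for all hyperlogarithms of weight $8$ on $P$? By Theorem \ref{T:main}(4), our webs for odd $p$ carry none. Theorem \ref{T:bound} rules out the most direct extension of the construction. It does not cover lattices without two hyperbolic planes, or varieties which are not modular.

\subsection{Shorter identities and rational arguments}
What is the least number of terms in an identity satisfied by all of $\cA_k$? Can its arguments be taken to be rational functions of independent variables?

\subsection{Geometric models}
The identity $(\mathcal Ab_2)$ descends to the quintic del Pezzo surface. Since $\Orth_6^-(\F_2)\simeq W(E_6)$, we expect the $45$ arguments of $(\mathcal Ab_3)$ to be Cayley's cross-ratios on the moduli space of marked cubic surfaces (compare \cite{AF}), but we have not proved this. It would be useful to have projective models for the images of $(V_i):Y\to P^{N_k}$ when $4\leq k\leq7$.

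\begin{thebibliography}{CGR}

\bibitem[AF]{AF} D.~Allcock, E.~Freitag, \emph{Cubic surfaces and Borcherds products}, Comment. Math. Helv. 77 (2002), 270--296.

\bibitem[BB]{BB} W.~Baily, A.~Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966), 442--528.

\bibitem[Bo]{Bo} R.~Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998), 491--562.

\bibitem[Br]{Br} F.~Brown, \emph{Polylogarithmes multiples uniformes en une variable}, C. R. Math. Acad. Sci. Paris 338 (2004), 527--532.

\bibitem[CP]{CP} A.-M.~Castravet, L.~Pirio, \emph{Hyperlogarithmic functional equations on del Pezzo surfaces}, arXiv:2301.06775.

\bibitem[CGR]{CGR} S.~Charlton, H.~Gangl, D.~Radchenko, \emph{On functional equations for Nielsen polylogarithms}, arXiv:1908.04770.

\bibitem[Ch]{Ch} K.-T.~Chen, \emph{Iterated path integrals}, Bull. Amer. Math. Soc. 83 (1977), 831--879.

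\bibitem[FS]{FS} E.~Freitag, R.~Salvati Manni, \emph{Modular forms for the even unimodular lattice of signature $(2,10)$}, J. Algebraic Geom. 16 (2007), 753--791.

\bibitem[Ga]{Ga} H.~Gangl, \emph{Functional equations for higher logarithms}, Selecta Math. 9 (2003), 361--377.

\bibitem[Go]{Go} A.~Goncharov, \emph{Geometry of configurations, polylogarithms, and motivic cohomology}, Adv. Math. 114 (1995), 197--318.

\bibitem[Gr]{Gr} P.~Griffiths, \emph{The legacy of Abel in algebraic geometry}, in: The legacy of Niels Henrik Abel, Springer, 2004.

\bibitem[GHS]{GHS} V.~Gritsenko, K.~Hulek, G.~K.~Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, J. Algebra 322 (2009), 463--478.

\bibitem[GN]{GN} V.~Gritsenko, V.~Nikulin, \emph{Automorphic forms and Lorentzian Kac--Moody algebras II}, Internat. J. Math. 9 (1998), 201--275.

\bibitem[HM]{HM} B.~Heim, A.~Murase, \emph{A characterization of holomorphic Borcherds lifts by symmetries}, Int. Math. Res. Not. (2015).

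\bibitem[Ko]{Ko} S.~Kond\=o, \emph{The moduli space of Enriques surfaces and Borcherds products}, J. Algebraic Geom. 11 (2002), 601--627.

\bibitem[LO]{LO} R.~Laza, K.~O'Grady, \emph{Birational geometry of the moduli space of quartic K3 surfaces}, arXiv:1607.01324.

\bibitem[MR]{MR} A.~Matveiakin, D.~Rudenko, \emph{Cluster polylogarithms I: quadrangular polylogarithms}, arXiv preprint, 2022.

\bibitem[Ni]{Ni} V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980), 103--167.

\bibitem[Pi]{Pi} L.~Pirio, \emph{Webs by conics on del Pezzo surfaces and hyperlogarithmic functional identities}, arXiv preprint, December 2022.

\bibitem[Ta]{Ta} D.~E.~Taylor, \emph{The geometry of the classical groups}, Heldermann, 1992.

\bibitem[Wo]{Wo} Z.~Wojtkowiak, \emph{Functional equations of iterated integrals with regular singularities}, Nagoya Math. J. 142 (1996), 145--159.

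\bibitem[Za]{Za} D.~Zagier, \emph{Polylogarithms, Dedekind zeta functions and the algebraic $K$-theory of fields}, in: Arithmetic algebraic geometry, Progr. Math. 89, Birkh\"auser, 1991, 391--430.

\end{thebibliography}

\end{document}
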